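\documentclass[10pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb,amsmath}
\usepackage{mathrsfs}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\tens}{\otimes}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\Sol}{Sol}

\numberwithin{equation}{section}

\title{Multiplayer XOR games of value one have perfect finite-dimensional strategies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bene Watts and Helton proved that a three-player XOR game of commuting operator value one has a perfect finite-dimensional strategy, and that such games can be recognized in polynomial time. For four or more players even decidability was left open. We prove both statements for every fixed number of players, and for sums modulo any integer. The proof iterates an exchange argument resembling the one by which Kasprzak, So\l{}tan and Woronowicz showed that finite quantum groups have only classical automorphisms. With the help of a connectivity theorem of Curtis we show that only a nilpotent obstruction survives this iteration.
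\end{abstract}

\maketitle

\section{XOR games and associated free groups}\label{games}

There is more than one way to describe separated parties who share a quantum state. One may give each party a finite-dimensional Hilbert space and form the tensor product, or one may ask only that the observables of different parties commute. For general nonlocal games the two descriptions are inequivalent, and in both of them the existence of a perfect strategy is undecidable (\cite{Slof1,Slof2,MIP}, see also \cite{CM,CJM} for many restricted classes of games). We will show that neither phenomenon occurs for perfect strategies of XOR games, whatever the number of players.

Fix integers $k\geq1$ and $\ell\geq2$ and write $[k]=\{1,\dotsc,k\}$. A \emph{$k$-player game modulo $\ell$} consists of a finite set $E$ of \emph{clauses}, surjections $q_i\colon E\to Q_i$ for $i\in[k]$ and a function $s\colon E\to\ZZ/\ell$. A referee draws $e\in E$ from a distribution of full support and sends the question $q_i(e)$ to the $i$-th player. The players answer with elements of $\ZZ/\ell$, and they win if the answers add up to $s(e)$. Games modulo $2$ are the \emph{XOR games}. We put $\chi(e)=\exp(2\pi\mathrm{i}\,s(e)/\ell)$.

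A \emph{commuting operator strategy} is a unit vector $\psi$ in a Hilbert space $\cH$ together with unitaries $A^i_q$ ($i\in[k]$, $q\in Q_i$) such that $(A^i_q)^\ell=1$ and unitaries with different upper indices commute. The probability of winning on the clause $e$ is the squared norm of the component of $\psi$ in the $\chi(e)$-eigenspace of
\[
A(e)=A^1_{q_1(e)}\dotsm A^k_{q_k(e)}.
\]
The \emph{commuting operator value} is the supremum of the overall winning probabilities, and a strategy is \emph{perfect} if $A(e)\psi=\chi(e)\psi$ for all $e$. A strategy is \emph{finite-dimensional} if $\cH=\cH_1\tens\dotsm\tens\cH_k$ with $\dim\cH_i<\infty$ and $A^i_q$ acts in the $i$-th leg.

The requirement $(A^i_q)^\ell=1$ is harmless. Suppose that $U^i_q$ are arbitrary unitaries on $\cH_i$ and that
\begin{equation}\label{unitary}
\bigl(U^1_{q_1(e)}\tens\dotsm\tens U^k_{q_k(e)}\bigr)\psi=\chi(e)\psi,\qquad e\in E.
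\end{equation}
Let $(\delta_t)_{t\in\ZZ/\ell}$ be the standard basis of $\CC^\ell$ and define $A^i_q$ on $\cH_i\tens\CC^\ell$ by
\[
A^i_q(\xi\tens\delta_t)=U^i_q\xi\tens\delta_{t+1}\quad(t\neq0),\qquad
A^i_q(\xi\tens\delta_0)=(U^i_q)^{1-\ell}\xi\tens\delta_1.
\]
Then $(A^i_q)^\ell=1$. Since $\chi(e)^{1-\ell}=\chi(e)$, these operators and the vector $\psi\tens\ell^{-1/2}\sum_t\delta_t^{\tens k}$ form a perfect strategy.

A two-player XOR game of value one can be won classically (\cite{CHTW}), but this fails for three players (\cite{Mermin}). Bene Watts, Harrow, Kanwar and Natarajan showed in \cite{BWHKN} that a \emph{symmetric} XOR game has value one exactly when \eqref{unitary} can be solved with all $\cH_i$ one-dimensional, which is a problem of linear algebra. Bene Watts and Helton proved the same for all three-player XOR games (\cite{BWH}). Their paper leaves open whether value one is decidable for $k\geq4$, and whether it is always attained in finite dimensions. We are not aware of an earlier answer to either question.

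One-dimensional solutions do not suffice in general, as can be seen from the well-known five-qubit ring state (cf.~\cite{ring}). Take $\ell=2$, $k=5$, $E=(\ZZ/2)^5$ and, with indices modulo $5$,
\[
q_i(x)=(x_i,\,x_{i-1}+x_{i+1}),\qquad s(x)=\sum_ix_ix_{i+1}.
\]
The Pauli matrices $U^i_{(a,b)}=X^aZ^b$ and the vector $\psi(y)=2^{-5/2}(-1)^{s(y)}$ satisfy \eqref{unitary}. Suppose that scalars $u^i_{ab}$ did so too, and put $\kappa_i=u^i_{00}u^i_{11}/(u^i_{01}u^i_{10})$. Take the multiplicative second difference of \eqref{unitary} in the variables $x_i,x_{i+1}$, with $x_{i-1}=1$ and $x_{i+2}=x_{i+3}=0$. Only players $i$ and $i+1$ contribute, and we get $\kappa_i^{-1}\kappa_{i+1}=-1$. This cannot hold all around a cycle of length five.

We now pass to groups, following the approach of \cite{BWHKN,BWH}. For a non-empty $S\subset[k]$ let $Q_S$ be the quotient of $E$ by the equivalence relation generated by the conditions $q_i(e)=q_i(e')$, $i\in S$. The game is \emph{connected} if $Q_{[k]}$ is a point. Every game is a disjoint union of connected ones. Strategies restrict to the components, and perfect finite-dimensional strategies for the components can be combined by a tensor product. So only connected games need to be considered. We also choose a base point $*\in E$, which makes all the $Q_i$ and $Q_S$ pointed sets. After adding a constant to the answers of the first player we may assume that $s(*)=0$.

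For a pointed set $X$ let $F(X)$ be the free group on $X\setminus\{*\}$, with $*$ standing for the unit. Put $F=F(E)$, let $\varphi_i\colon F\to F(Q_i)$ be induced by $q_i$, and set
\[
N_i=\ker\varphi_i,\qquad N_S=\prod_{i\in S}N_i=\ker\bigl(F\to F(Q_S)\bigr).
\]
We extend $\chi$ to a character of $F$. A strategy defines commuting representations $\theta_i$ of the groups $F(Q_i)$ by $\theta_i(q)=A^i_q(A^i_*)^{-1}$, and hence a representation
\[
V(w)=\theta_1\bigl(\varphi_1(w)\bigr)\dotsm\theta_k\bigl(\varphi_k(w)\bigr),\qquad w\in F,
\]
with $V(e)=A(e)A(*)^{-1}$. If each clause is lost with probability at most $\varepsilon$, then $\|A(e)\psi-\chi(e)\psi\|\leq2\sqrt\varepsilon$, so $\|V(w)\psi-\chi(w)\psi\|\leq4|w|\sqrt\varepsilon$, where $|w|$ is the length of $w$. As $V$ is trivial on $\bigcap_iN_i$, a game of commuting operator value one satisfies
\begin{equation}\label{necessary}
\chi(w)=1,\qquad w\in N_1\cap\dotsb\cap N_k.
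\end{equation}
Testing \eqref{necessary} is a subgroup membership problem in the direct product of the groups $F(Q_i)$ and a cyclic group. Problems of this kind are in general undecidable (\cite{Mih}).

Our first step resembles the proof of \cite[Theorem 3.1]{KSW}. There one expression is expanded in two ways, which yields an exchange relation $V_{234}V_{135}=V_{135}V_{234}$. The two factors have a single leg in common, so their entries in this leg must commute. The same pattern occurs for a perfect strategy. For $u,v\in F$ we have
\[
V(u)V(v)\psi=\chi(u)\chi(v)\psi=V(v)V(u)\psi.
\]
If $k=3$, $u\in N_1$ and $v\in N_2$, this reads $V(u)_{23}V(v)_{13}\psi=V(v)_{13}V(u)_{23}\psi$. The first two legs cancel, and the entries in the third leg commute on $\psi$. In terms of $F$, the commutator $[u,v]$ is seen neither by the first two players nor by $\chi$. Such commutators were used in \cite{BWH}, and they are familiar from the theory of subdirect products (\cite{BM}).

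With more players the argument can be repeated, one leg being cancelled each time. In Section \ref{commutators} we show that this produces every word which lies deep enough in the lower central series of each of the subgroups concerned. In Sections \ref{retractions} and \ref{results} we use this fact to correct a word for one set $S$ of players at a time, without spoiling earlier corrections. The outcome is that \eqref{necessary} can be tested in a nilpotent group whose class depends only on $k$.

Our conventions are $a^b=b^{-1}ab$, $[a,b]=a^{-1}a^b$, $\gamma_1(R)=R$ and $\gamma_{n+1}(R)=[\gamma_n(R),R]$. Free groups may have infinite rank. All constants below are given by explicit recursions, so they are computable from the parameters on which they are said to depend.

\section{Commutators of normal subgroups of free groups}\label{commutators}

By an \emph{iterated commutator} we mean a commutator with one or more entries and any arrangement of brackets. For normal subgroups $R_1,\dotsc,R_r$ of a group, let $J(R_1,\dotsc,R_r)$ be the subgroup generated by the iterated commutators in which some $r$ distinct positions are occupied by elements of $R_1,\dotsc,R_r$ respectively. These are the words produced by repeating the exchange argument, and they lie in $R_1\cap\dotsb\cap R_r$. We need a partial converse. The first step is a standard fact (cf.~\cite{Wu}).

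\begin{lemma}\label{colours}
Let $Y_1,\dotsc,Y_r$ be disjoint subsets of a basis of a free group $P$. Let $p_i$ be the endomorphism of $P$ which kills $Y_i$ and fixes the other letters.
\begin{enumerate}
\item If $g_i\in p_i(P)$ satisfy $p_j(g_i)=p_i(g_j)$ for all $i,j$, then there is $g\in P$ with $p_i(g)=g_i$ for all $i$.
\item The group $\bigcap_i\ker p_i$ is generated by those iterated commutators of letters and their inverses which involve each of $Y_1,\dotsc,Y_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $p_i$ are commuting idempotents. If $p_j(g)=g_j$ for $j<i$, then $g'=g\,p_i(g)^{-1}g_i$ satisfies $p_j(g')=g_j$ for $j\leq i$. This proves (1).

Let $P_t$ be generated by the iterated commutators of letters and their inverses which involve each of $Y_1,\dotsc,Y_t$. Then $P_0=P$, and $P_t$ is normal because $a^x=a[a,x]$. A generator of $P_t$ is either fixed by $p_{t+1}$, or it is killed by $p_{t+1}$ and belongs to $P_{t+1}$. Hence $p_{t+1}(u)\equiv u$ modulo $P_{t+1}$ for $u\in P_t$, so that $P_t\cap\ker p_{t+1}=P_{t+1}$. Now (2) follows by induction.
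\end{proof}

We will use the connectivity theorem of Curtis (\cite{Curtis}) in the following form: if $D$ is a connected simplicial group which is free in each degree, then
\begin{equation}\label{curtis}
\pi_d\bigl(\gamma_{2^r}(D)\bigr)=0,\qquad0\leq d\leq r.
\end{equation}
The theorem is usually stated for groups with bases stable under the degeneracies, but this is no restriction. Indeed, $D$ receives a weak equivalence from a group with such bases. This map induces a weak equivalence of the abelianizations, which compute the homology of the classifying spaces. By \cite{Dold} it does so on their Lie powers $\gamma_n/\gamma_{n+1}$, and by the five lemma on each $\gamma_n$.

The link between intersections of normal subgroups and homotopy groups in the next proof comes from \cite{Wu,EM}. For $r=2$ compare \cite{HK}.

\begin{proposition}\label{deep}
For any normal subgroups $R_1,\dotsc,R_r$ of a free group $P$ we have
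\[
\gamma_{2^r}(R_1)\cap\dotsb\cap\gamma_{2^r}(R_r)\subset J(R_1,\dotsc,R_r).
\]
\end{proposition}

\begin{proof}
Let $Y_1,\dotsc,Y_r$ be disjoint copies of the sets $R_1,\dotsc,R_r$, and let $\bar y\in R_i$ correspond to $y\in Y_i$. Let $G$ be the free simplicial group with the following non-degenerate generators. In degree $0$ we take a basis of $P$ and all the $y$. In degree $1$ we take one generator $b_y$ for each $y$, with faces $y^{-1}\bar y$ and $1$. The retraction $\epsilon\colon G_0\to P$ given by $y\mapsto\bar y$ identifies $\pi_0(G)$ with $P$.

For $S\subset[r]$ let $G^S$ be the quotient of $G$ obtained by killing, in each degree, the degeneracies of the elements of $\bigcup_{i\in S}Y_i$. This is a simplicial group which is free in each degree. By Lemma \ref{colours}(1) every map
\begin{equation}\label{matching}
G^S\longrightarrow\lim_{T\supsetneq S}G^T
\end{equation}
is surjective, and so it is a Kan fibration. From now on limits are taken over the poset of non-empty subsets of $[r]$. The diagram $(G^S)$ is Reedy fibrant, so the canonical map $\lim G^S\to\holim G^S$ is a weak equivalence (\cite[Section 19.9]{Hir}). Moreover, \eqref{matching} for $S=\emptyset$ gives $\lim G^S=G/I$, where $I$ is the intersection of the kernels of the maps $G\to G^{\{i\}}$. Therefore
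\[
\pi_0\bigl(\lim G^S\bigr)=P/\epsilon(I_0),
\]
and $\epsilon(I_0)\subset J(R_1,\dotsc,R_r)$ by Lemma \ref{colours}(2).

The identity component of $G^S$ is connected, and it is free in each degree by the Nielsen--Schreier theorem. Let $D^S$ be the term $\gamma_{2^r}$ of its lower central series. The $D^S$ form a subdiagram of $(G^S)$. By \eqref{curtis} they are $r$-connected Kan complexes, while the nerve of our poset has dimension $r-1$. By obstruction theory $\holim D^S$ is connected (cf.~\cite[Chapter XI]{BK}).

Now take $w\in\bigcap_i\gamma_{2^r}(R_i)\subset G_0$. For $i\in S$ the group $R_i$ is mapped into the identity component of $G^S$. Thus $w$ defines a vertex of $\lim D^S$. The vertices $w$ and $1$ lie in the same component of $\holim D^S$, hence of $\holim G^S$, and hence of $\lim G^S$. This means that $w\in\epsilon(I_0)$.
\end{proof}

\begin{corollary}\label{distr}
Let $R,R_1,\dotsc,R_r$ be normal subgroups of a free group, where $r\geq1$. If $n\geq1$ and $c\geq4^{rn}$, then
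\[
\bigcap_{j=1}^r\gamma_c(RR_j)\subset\gamma_n(R)\cdot\bigcap_{j=1}^r\gamma_n(R_j).
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{deep} to the list in which each $RR_j$ is repeated $2n-1$ times. The left hand side is then contained in a product of iterated commutator subgroups, each of which has $2n-1$ marked entries equal to $RR_j$ for every $j$, the other entries being the whole group. For normal subgroups we have $[AB,C]=[A,C][B,C]$. So each of these subgroups is a product of terms in which every marked entry $RR_j$ is replaced by $R$ or by $R_j$. A term in which $R$ was chosen at least $n$ times lies in $\gamma_n(R)$. In any other term each $R_j$ was chosen at least $n$ times, and so the term lies in $\bigcap_j\gamma_n(R_j)$.
\end{proof}

\section{Approximate retractions in free products}\label{retractions}

Throughout this section $\Omega$ is a free group. For a pointed set $X$ let $p\colon F(X)*\Omega\to\Omega$ be the retraction which kills $X$, and put $\Phi(X)=\ker p$. This group is free on the elements $x^g$ with $x\in X\setminus\{*\}$ and $g\in\Omega$. When $X=\{*,x\}$ we write simply $\Phi$. In general $\Phi(X)$ is a free product of copies of $\Phi$, so an endomorphism $\rho$ of $\Phi$ defines an endomorphism $\rho_X$ of $\Phi(X)$.

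A map of pointed sets $X\to X'$ induces a homomorphism $\varphi\colon F(X)*\Omega\to F(X')*\Omega$. Each copy of $\Phi$ is either killed by $\varphi$ or mapped identically onto another copy. Thus operations in the two variables of $x^g$ can be interchanged:
\begin{equation}\label{interchange}
\varphi\bigl(\rho_X(u)\bigr)=\rho_{X'}\bigl(\varphi(u)\bigr),\qquad u\in\Phi(X).
\end{equation}

For a normal subgroup $M$ of $\Omega$ we put
\[
B^n_M(X)=\Phi(X)\cap\gamma_n\bigl(\Phi(X)M\bigr),
\]
again omitting $X$ when $X=\{*,x\}$. These normal subgroups decrease with $n$ and increase with $M$. For the trivial group $M$ we get $\gamma_n(\Phi(X))$.

\begin{lemma}\label{jets}
Let $M$ be a normal subgroup of $\Omega$, let $n,m\geq1$ and let $c>nm^2$.
\begin{enumerate}
\item There is an endomorphism $\tau$ of $\Phi$ such that $\tau(u)\equiv u$ modulo $B^n_M$ for all $u\in\Phi$, and $\tau(B^c_M)\subset\gamma_m(\Phi)$.
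\item If $M'$ is a normal subgroup of $\Omega$ and $\rho$ is an endomorphism of $\Phi$ with $\rho(B^n_M)\subset B^m_{M'}$, then $\rho_X\bigl(B^c_M(X)\bigr)\subset B^m_{M'}(X)$ for all $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a basis of the free group $M$. Let $Z_0$ consist of the $x^t$, where $t$ runs over representatives of $\Omega/M$, and put
\[
Z_{a+1}=\bigl\{[z,y]\bigm|z\in Z_a,\ y\in Y\bigr\},\qquad Z_a^M=\bigl\{z^g\bigm|z\in Z_a,\ g\in M\bigr\}.
\]
The set $Z_0^M$ is a basis of $\Phi$ which is freely permuted by $M$. We have $[z,y]^g=(z^g)^{-1}z^{yg}$, and the pairs $\{g,yg\}$ are the edges of a tree with vertex set $M$. Hence $Z_0\cup Z_1^M$ is also a basis, and $M$ permutes $Z_1^M$ freely. Repeating this we obtain the basis
\[
Z_0\cup\dotsb\cup Z_{n-1}\cup Z_n^M
\]
of $\Phi$. Note that $Z_n^M\subset B^n_M$. Let $W(X)$ be the normal closure in $\Phi(X)$ of all the copies of $Z_n^M$. We claim that
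\begin{equation}\label{claim}
B^c_M(X)\subset W(X)\,\gamma_m\bigl(\Phi(X)\bigr).
\end{equation}

Put $\Lambda=\Phi(X)M$. The subgroup $W(X)$ is normal in $\Lambda$. Let $P=\Phi(X)/W(X)$. The abelianization of $P$ is generated by the copies of $Z_0,\dotsc,Z_{n-1}$. Since $z^y=z[z,y]$, the spans of the copies of $Z_a\cup\dotsb\cup Z_{n-1}$ form a filtration of length at most $n$ on whose factors $M$ acts trivially. The $d$-th tensor power of the abelianization then has such a filtration of length at most $dn$. So does its quotient $\gamma_d(P)/\gamma_{d+1}(P)$, on which $\Phi(X)$ acts trivially. Define $L_1=\Phi(X)$ and $L_{a+1}=[L_a,\Lambda]$. As $\sum_{d<m}dn<c$, we conclude that $L_c\subset W(X)\gamma_m(\Phi(X))$.

The three subgroups lemma gives $[\Phi(X),\gamma_a(\Lambda)]\subset L_{a+1}$. By induction $\gamma_a(\Lambda)=L_a\gamma_a(M)$ for all $a$. Since $\Phi(X)\cap M$ is trivial, we get $B^c_M(X)=L_c$, and \eqref{claim} follows.

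For (1) let $\tau$ kill $Z_n^M$ and fix $Z_0,\dotsc,Z_{n-1}$. The congruence holds on the basis, and the inclusion follows from \eqref{claim}. In (2) the endomorphism $\rho_X$ maps both factors on the right of \eqref{claim} into the normal subgroup $B^m_{M'}(X)$.
\end{proof}

One may think of $\tau$ as a truncated Taylor expansion along $M$. We need a truncation which also respects the filtrations given by several other subgroups. Let $M_1,\dotsc,M_r$ be normal subgroups of $\Omega$, where $r\geq1$. For $T\subset[r]$ put $M_T=\prod_{j\in T}M_j$. We write $B^n_T$ for $B^n_{M_T}$ and $B^n_j$ for $B^n_{M_j}$. In particular $B^n_\emptyset=\gamma_n(\Phi)$.

Corollary \ref{distr} carries over to these subgroups. If $\cV$ is a non-empty family of subsets of $[r]$, $T_0\subset[r]$ and $c\geq4^{|\cV|n}$, then
\begin{equation}\label{distrB}
\bigcap_{T\in\cV}B^c_{T_0\cup T}\subset B^n_{T_0}\cdot\bigcap_{T\in\cV}B^n_T.
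\end{equation}
Indeed, the corollary, applied in the free group $\langle x\rangle*\Omega$, writes an element of the left hand side as $ab$ with $a\in\gamma_n(\Phi M_{T_0})$ and $b\in\bigcap_T\gamma_n(\Phi M_T)$. The retraction $p$ maps each of these two groups into itself, and $p(a)p(b)=1$. So $ab=\bigl(a\,p(a)^{-1}\bigr)\bigl(p(b)^{-1}b\bigr)$ is a decomposition of the required kind.

\begin{lemma}\label{compatible}
For every $n$ there is $c\geq n$, depending only on $r$ and $n$, with the following property. For each $j\in[r]$ there is an endomorphism $\rho$ of $\Phi$ such that for every pointed set $X$
\begin{enumerate}
\item $\rho_X(u)\equiv u$ modulo $B^n_j(X)$ for all $u\in\Phi(X)$,
\item $\rho_X\bigl(B^c_j(X)\bigr)\subset\gamma_n\bigl(\Phi(X)\bigr)$,
\item $\rho_X\bigl(B^c_h(X)\bigr)\subset B^n_h(X)$ for all $h\in[r]\setminus\{j\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cU$ be a family of subsets of $[r]\setminus\{j\}$ which is closed under passing to larger subsets of $[r]\setminus\{j\}$. We show by induction on $|\cU|$ that for every $n$ there are $c\geq n$, depending only on $n$ and $|\cU|$, and an endomorphism $\rho$ of $\Phi$ such that
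\begin{equation}\label{induct}
\rho(u)\equiv u\ \text{ modulo }B^n_j\quad(u\in\Phi),\qquad\qquad\rho\bigl(B^c_{T\cup\{j\}}\bigr)\subset B^n_T\quad(T\in\cU).
\end{equation}
For the empty family we take the identity map. Any other family has the form $\cU\cup\{T_0\}$, where $T_0\notin\cU$ is a minimal member and the statement is known for $\cU$.

Given $n$, put $\cV=\cU\cup\{\{j\}\}$ and $n'=4^{|\cV|n}$. Let $c'$ and $\rho'$ satisfy \eqref{induct} for $\cU$ and $n'$, and put $c=c'n^2+1$. By Lemma \ref{jets}(1) there is an endomorphism $\tau$ of $\Phi$ with
\[
\tau(u)\equiv u\ \text{ modulo }B^{c'}_{T_0\cup\{j\}},\qquad\qquad\tau\bigl(B^c_{T_0\cup\{j\}}\bigr)\subset\gamma_n(\Phi).
\]

Let $z$ belong to a fixed basis of $\Phi$ and put $v=z^{-1}\tau(z)\in B^{c'}_{T_0\cup\{j\}}$. For $T\in\cU$ we have $T_0\cup T\in\cU$ and $v\in B^{c'}_{T_0\cup T\cup\{j\}}$, so $\rho'(v)\in B^{n'}_{T_0\cup T}$. Furthermore $\rho'(v)\equiv v$ modulo $B^{n'}_j$, so $\rho'(v)\in B^{n'}_{T_0\cup\{j\}}$. By \eqref{distrB} and normality we can write
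\[
\rho'(v)=b_za_z,\qquad b_z\in\bigcap_{T\in\cV}B^n_T,\quad a_z\in B^n_{T_0}.
\]
Define $\rho$ on the basis by
\[
\rho(z)=\rho'(z)\,b_z=\rho'\bigl(\tau(z)\bigr)\,a_z^{-1}.
\]
By the first expression $\rho$ agrees with $\rho'$ modulo $B^n_T$ for all $T\in\cV$. This gives the congruence in \eqref{induct} and the inclusions for $T\in\cU$. By the second expression $\rho$ agrees with $\rho'\circ\tau$ modulo $B^n_{T_0}$. As $\rho'\circ\tau$ maps $B^c_{T_0\cup\{j\}}$ into $\gamma_n(\Phi)\subset B^n_{T_0}$, the inclusion for $T_0$ holds as well. The induction is complete.

Finally take for $\cU$ the family of all subsets of $[r]\setminus\{j\}$. Then (1) holds on each free factor of $\Phi(X)$, and hence everywhere. The cases $T=\emptyset$ and $T=\{h\}$ of \eqref{induct} give (2) and (3) for $X=\{*,x\}$. By Lemma \ref{jets}(2) they hold for all $X$ once $c$ is replaced by $cn^2+1$.
\end{proof}

\begin{proposition}\label{local}
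For every $n$ there is $c\geq n$, depending only on $r$ and $n$, with the following property. Let $\varphi_i\colon F(X)*\Omega\to F(X_i)*\Omega$ be a non-empty family of homomorphisms induced by maps of pointed sets. Suppose that $w\in F(X)*\Omega$ satisfies
\[
\varphi_i(w)\in\gamma_c\bigl(\Phi(X_i)M_j\bigr)
\]
for all $i$ and all $j\in[r]$. Then there is $u\in\bigcap_{j=1}^r\gamma_n\bigl(\Phi(X)M_j\bigr)$ such that $\varphi_i(wu^{-1})\in\gamma_n\bigl(\Phi(X_i)\bigr)$ for all $i$.
\end{proposition}

\begin{proof}
Put $n_r=n$. For $j=r,\dotsc,1$ apply Lemma \ref{compatible} to the number $n_j$ and the index $j$. Call the resulting constant $n_{j-1}$ and the resulting endomorphism $\rho^j$. We take $c=n_0$.

The element $p(w)=p(\varphi_i(w))$ lies in $\gamma_c(M_j)$ for all $j$. So $w\,p(w)^{-1}$ satisfies the hypothesis, and if $u$ works for this element, then $u\,p(w)$ works for $w$. We may therefore assume that $w\in\Phi(X)$. Define
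\[
u_0=w,\qquad u_j=\rho^j_X(u_{j-1})^{-1}u_{j-1}\quad(1\leq j\leq r).
\]
We claim that
\[
u_j\in B^{n_j}_h(X)\quad(1\leq h\leq j),\qquad\qquad\varphi_i(u_j)\equiv\varphi_i(w)\ \text{ modulo }\gamma_{n_j}\bigl(\Phi(X_i)\bigr).
\]
This is trivial for $j=0$. Assume it for $j-1$. The first assertion for $j$ follows from part (1) of Lemma \ref{compatible} when $h=j$, and from part (3) when $h<j$. The hypothesis on $w$ and the second assertion for $j-1$ give $\varphi_i(u_{j-1})\in B^{n_{j-1}}_j(X_i)$. Thus, by \eqref{interchange} and part (2) of the lemma,
\[
\varphi_i\bigl(\rho^j_X(u_{j-1})\bigr)=\rho^j_{X_i}\bigl(\varphi_i(u_{j-1})\bigr)\in\gamma_{n_j}\bigl(\Phi(X_i)\bigr).
\]
This proves the second assertion for $j$. We now take $u=u_r$.
\end{proof}

\section{Nilpotency results}\label{results}

We return to the notation of Section \ref{games}.

\begin{theorem}\label{group}
For all $k,n\geq1$ there is $c=c(k,n)\geq n$ such that, for any pointed set $E$ and any pointed surjections $q_i\colon E\to Q_i$ $(i\in[k])$, we have
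\[
\bigcap_{i=1}^kN_i\,\gamma_c\bigl(N_{[k]}\bigr)\subset\Bigl(\,\bigcap_{i=1}^kN_i\Bigr)\,\gamma_n\bigl(N_{[k]}\bigr).
\]
\end{theorem}

\begin{proof}
Let $\cU$ be a family of non-empty subsets of $[k]$ which contains $[k]$ and is closed under passing to larger subsets. Put
\[
\Sol_\cU(n)=\bigcap_{T\in\cU}\,\bigcap_{i\in T}N_i\,\gamma_n(N_T).
\]
Let $S$ be maximal among the non-empty subsets of $[k]$ outside $\cU$. We will show that for every $n$ there is $c\geq n$, depending only on $k$ and $n$, such that
\begin{equation}\label{step}
\Sol_\cU(c)\subset\Sol_{\cU\cup\{S\}}(n)\,\gamma_n\bigl(N_{[k]}\bigr).
\end{equation}
This is enough. For $\cU=\{[k]\}$ the group $\Sol_\cU(c)$ is the left hand side in the theorem. If $\cU$ consists of all non-empty subsets, then the singletons show that $\Sol_\cU(n)=\bigcap_iN_i$. One passes from the first family to the second in $2^k-2$ steps, choosing the constants in reverse order.

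We first describe what the players in $S$ see. Choose a representative in each fibre of $E\to Q_S$, the base point being one of them, and let $t(e)$ be the representative of the fibre of $e$. The representatives generate a copy of $\Omega=F(Q_S)$ in $F$. Let $X$ be the pointed set obtained from $E$ by collapsing all the representatives to the base point. Replacing each remaining generator $e$ of $F$ by $e\,t(e)^{-1}$, we get
\[
F=F(X)*\Omega.
\]
For $i\in S$ the elements $q_i(t(e))$ are representatives of the fibres of $Q_i\to Q_S$. In the same way they give $F(Q_i)=F(X_i)*\Omega$. Since $\varphi_i\bigl(e\,t(e)^{-1}\bigr)=q_i(e)\,q_i(t(e))^{-1}$, the homomorphism $\varphi_i$ is induced by a pointed surjection $X\to X_i$. The retraction $p$ is the natural map $F\to F(Q_S)$. Hence, with $M_j=\ker\bigl(F(Q_S)\to F(Q_{S\cup\{j\}})\bigr)$,
\[
N_S=\Phi(X),\qquad N_{S\cup\{j\}}=\Phi(X)M_j\quad(j\notin S).
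\]

Put $n'=4^{2^kn}$. Let $c$ be the largest of the constants which Proposition \ref{local} assigns to $n'$ for $1\leq r\leq k$. Take $w\in\Sol_\cU(c)$. For $j\notin S$ we have $S\cup\{j\}\in\cU$, so $\varphi_i(w)\in\gamma_c\bigl(\Phi(X_i)M_j\bigr)$ for all $i\in S$. As $\varphi_i$ maps $N_S$ onto $\Phi(X_i)$, the proposition yields an element $u$ with
\[
u\in\bigcap_{j\notin S}\gamma_{n'}\bigl(N_{S\cup\{j\}}\bigr),\qquad wu^{-1}\in\bigcap_{i\in S}N_i\,\gamma_{n'}(N_S).
\]

Each $T\in\cU$ contains some $j\notin S$, because $S\notin\cU$. Therefore $u\in\gamma_{n'}(N_SN_T)$ for all $T\in\cU$. By Corollary \ref{distr}
\[
u=ab,\qquad a\in\gamma_n(N_S),\quad b\in\bigcap_{T\in\cU}\gamma_n(N_T).
\]
Both $w$ and $b$ lie in $\Sol_\cU(n)$, and so does $wb^{-1}$. On the other hand $wb^{-1}=wu^{-1}a$ lies in $N_i\gamma_n(N_S)$ for all $i\in S$. Thus $wb^{-1}\in\Sol_{\cU\cup\{S\}}(n)$. Since $b\in\gamma_n(N_{[k]})$, this proves \eqref{step}.
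\end{proof}

From now on $c=c(k,2)$. Let $\GG_i$ be the group of elements with constant term $1$ in the ring of non-commutative polynomials over $\ZZ$ in variables $\xi_q$ ($q\in Q_i\setminus\{*\}$), taken modulo the terms of degree at least $c$. By Magnus' theorem (\cite[Chapter 5]{MKS}) the homomorphism $\mu_i\colon F(Q_i)\to\GG_i$ with $\mu_i(q)=1+\xi_q$ has kernel $\gamma_c(F(Q_i))$. Put
\[
\mu=(\mu_1\circ\varphi_1,\dotsc,\mu_k\circ\varphi_k)\colon F\longrightarrow\GG_1\times\dotsb\times\GG_k,
\]
so that $\ker\mu=\bigcap_iN_i\gamma_c(F)$.

Let $H=\mu(F)$, and let $H_d$ consist of the elements of $H$ with no terms of degrees $1,\dotsc,d-1$. Thus $H_1=H$ and $H_c$ is trivial. For $1\leq d<c$ the coefficients in degree $d$ define a homomorphism $\lambda_d\colon H_d\to\ZZ^{m_d}$ with kernel $H_{d+1}$, where $m_d\leq k|E|^d$.

\begin{theorem}\label{main}
For a connected $k$-player game modulo $\ell$ with $s(*)=0$ the following are equivalent:
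\begin{enumerate}
\item the commuting operator value is one,
\item $\chi$ is trivial on $N_1\cap\dotsb\cap N_k$,
\item $\chi$ is trivial on $\ker\mu$,
\item there is a perfect finite-dimensional strategy.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (1)$\Rightarrow$(2) is \eqref{necessary}, and (4)$\Rightarrow$(1) is obvious. For a connected game $N_{[k]}=F$, so Theorem \ref{group} gives $\ker\mu\subset\bigl(\bigcap_iN_i\bigr)[F,F]$. Hence (2)$\Rightarrow$(3).

Assume (3) and regard $\chi$ as a character of $H$. We first show that it factors through a finite quotient of $\prod_i\GG_i$. Let $b\geq0$ be an integer such that no prime occurs with exponent greater than $b$ in a non-zero invariant factor of any of the inclusions $\lambda_d(H_d)\subset\ZZ^{m_d}$. Then
\begin{equation}\label{divis}
\lambda_d(H_d)\cap\ell^a\ZZ^{m_d}\subset\ell^{a-b}\lambda_d(H_d),\qquad a\geq b.
\end{equation}
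Moreover $j\binom{\ell^t}{j}$ is divisible by $\ell^t$. So for $g\in H$ and $t\geq c$ we have, coefficientwise,
\begin{equation}\label{powers}
g^{\ell^t}=\sum_{j=0}^{c-1}\binom{\ell^t}{j}(g-1)^j\equiv1\pmod{\ell^{t-c}}.
\end{equation}

Put $a_d=(c-d+1)(b+c)$. Suppose that $d<c$, $h\in H_d$ and $h\equiv1$ modulo $\ell^{a_d}$. By \eqref{divis} there is $g\in H_d$ such that
\[
h'=h\,g^{-\ell^{a_d-b}}\in H_{d+1}.
\]
By \eqref{powers} we have $h'\equiv1$ modulo $\ell^{a_{d+1}}$, and $\chi(h')=\chi(h)$ because $\chi^\ell=1$. As $H_c$ is trivial, it follows that $\chi(h)=1$ whenever $h\in H$ is congruent to $1$ modulo $\ell^{a_1}$.

Let $\bar\GG_i$ be the finite group obtained from $\GG_i$ by reducing coefficients modulo $\ell^{a_1}$. We have shown that $\chi$ descends to the image $\bar H$ of $H$ in $\prod_i\bar\GG_i$. Let $\cH_i$ be the space of the left regular representation of $\bar\GG_i$, let $U^i_q$ be the translation by the image of $\mu_i(q)$, and put
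\[
\psi=|\bar H|^{-1/2}\sum_{h\in\bar H}\overline{\chi(h)}\,\delta_h\in\cH_1\tens\dotsm\tens\cH_k.
\]
Translation by $h\in\bar H$ multiplies $\psi$ by $\chi(h)$. Thus \eqref{unitary} holds, and the construction following \eqref{unitary} gives (4).
\end{proof}

The constant $c$ produced by our recursions is very large, and we have made no attempt to reduce it. What matters for the following statement is that it depends only on $k$.

\begin{corollary}
A $k$-player game modulo $\ell$, and in particular a $k$-player XOR game, has commuting operator value one if and only if it has a perfect finite-dimensional strategy. This property is decidable, even when $k$ and $\ell$ are part of the input. For fixed $k$ and $\ell$ it is decidable in polynomial time, and a game which has it can be won using polynomially many qubits.
\end{corollary}

\begin{proof}
As explained in Section \ref{games}, we may treat the connected components separately and assume that $s(*)=0$. The first statement is then contained in Theorem \ref{main}. Since $c$ is computable from $k$, it remains to test condition (3) and to bound the dimension.

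Let $K_d$ be the group of pairs $(\mu(w),\chi(w))$ with $w\in F$ and $\mu(w)\in H_d$. Condition (3) says that $K_c$ is trivial. The group $K_1$ is generated by the pairs $(\mu(e),\chi(e))$, $e\in E$. Suppose that $d<c$ and that generators $g_1,\dotsc,g_t$ of $K_d$ are known. Compute a basis of the lattice of all $v\in\ZZ^t$ with $\sum_jv_j\lambda_d(g_j)=0$, where $\lambda_d$ is applied to the first coordinate. The corresponding elements $g_1^{v_1}\dotsm g_t^{v_t}$ generate $K_{d+1}$ modulo $[K_d,K_d]$. As $K_d$ is nilpotent of class less than $c$, the group $[K_d,K_d]$ is generated by the left-normed commutators of the $g_j$ of lengths $2,\dotsc,c-1$. So we obtain generators of $K_{d+1}$, and after $c-1$ rounds we know whether $K_c$ is trivial.

Now fix $k$ and $\ell$. A group element is stored as a sign or root of unity together with polynomially many integers. The lattice basis can be found in polynomial time (\cite{KB}), and powers are evaluated by the binomial formula. Each round therefore takes time polynomial in the size of its input, and the number of rounds is constant. So the whole computation takes polynomial time. In particular the lattices $\lambda_d(H_d)$ have generating sets of polynomial bit length. Hence the number $b$ in the proof of Theorem \ref{main} can be taken polynomial in $|E|$. The same is then true of $a_1$ and of $\log|\bar\GG_i|$, and the $i$-th player uses a space of dimension $\ell\,|\bar\GG_i|$.
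\end{proof}

\end{document}
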